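\documentclass[10pt]{amsart}
\usepackage{amssymb,microtype}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\stealth}{\operatorname{stealth}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Exact crystallization of stealthy configurations]{Exact crystallization of stealthy configurations\\ in $2$, $8$, and $24$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

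\begin{abstract}
We show that in $\R^2$, $\R^8$, and $\R^{24}$, every particle configuration of density~$1$ whose stealth radius is sufficiently close to the maximum is exactly a translate of a lattice. The maximum itself is attained only by isometric copies of the triangular, $E_8$, and Leech lattices. No randomness, invariance, periodicity, or separation is assumed, and defects of density zero are excluded as well.
\end{abstract}

\maketitle

\section{Introduction}

A system of point particles is stealthy when its diffraction pattern has a gap around the origin, so that long waves do not detect it \cite{FPSS,TZS}. At fixed density, a small gap leaves room for disorder and for sliding layers \cite{ZST}, while a large gap is expected to force a crystal. Cohen, Cohn, and Viazovska \cite{CCV} recently found the largest gap in $\R^8$ and $\R^{24}$. They proved that among isometry-invariant, locally square-integrable point processes of intensity~$1$, the unique optimizers are the $E_8$ and Leech lattice processes.

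Because their theorem concerns invariant ensembles, it cannot see a defect of density zero, such as one dislocation or one grain boundary. It also places no restriction on a system whose gap falls just short of the maximum. In this paper we prove that such systems are perfect crystals too, and we do so for each individual configuration.

By a \emph{configuration} we mean a multiset $X$ in $\R^d$ whose counting measure $\mu_X$ is tempered. Let $B_r(x)$ be the open ball of radius $r$ about $x$, and let $B_r=B_r(0)$. We say $X$ \emph{has gap $r$} if
\begin{equation}\label{eq:gap}
\sum_{x\in X}\varphi(x)=\int_{\R^d}\varphi(x)\,dx
\end{equation}
for all Schwartz functions $\varphi$ whose Fourier transform is supported in $B_r$. When $r>0$, this condition includes the normalization that $X$ has density~$1$. The \emph{stealth radius} $\stealth(X)$ is the largest such $r$.

Let $\Lambda_2$, $\Lambda_8$, and $\Lambda_{24}$ be the triangular, $E_8$, and Leech lattices of covolume~$1$. Their stealth radii are
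\[
r_2=(4/3)^{1/4},\qquad r_8=\sqrt2,\qquad r_{24}=2.
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,8,24\}$. There is a constant $\eps_d>0$ such that every configuration $X$ in $\R^d$ with
\[
\stealth(X)>r_d-\eps_d
\]
is a translate of a lattice. Furthermore, every configuration satisfies $\stealth(X)\le r_d$, with equality if and only if $X$ is isometric to $\Lambda_d$.
\end{theorem}

The theorem of \cite{CCV} follows by applying Theorem~\ref{thm:main} to each sample of a point process. The analogous statements for sphere packing and energy minimization are false, since deleting a particle changes neither the density nor the average energy. In those problems, uniqueness is proved among periodic or invariant competitors \cite{CE,CCV,FP}, and near-optimal packings are only approximately lattices, in most places \cite{BRR}.

The inequality $\stealth(X)\le r_d$ is the easy part, and it rests entirely on earlier work. We deduce it from the linear programming bound in \cite{CCV}, which adapts that of Cohn and Elkies \cite{CE}, using the auxiliary functions of Viazovska \cite{V}, of Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV}, and of OpenAI \cite{OAI}. The last of these is a recent computer-assisted preprint, which we use only when $d=2$. The optimality of the triangular lattice was conjectured in \cite{TZS} and is listed as open in \cite{CCV,Park}. Our contribution is the rigidity, both at the maximum and below it.

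The closest precedents we know for this rigidity are one-dimensional. Fan, Percus, Stillinger, and Stillinger \cite{FPSS} showed that a large enough gap forces a periodic system on the line to be equally spaced, and Borichev, Sodin, and Weiss \cite{BSW} proved periodicity for integer-valued stationary sequences with a spectral gap. In every dimension, a stealthy process is determined by its restriction to the complement of a bounded set or a strictly convex cone \cite{GL,LR}, but that form of rigidity does not imply order. Morse, Steinhardt, and Torquato \cite{MST} argued that the stealthiest configuration is always a lattice. A gap in their argument is pointed out in \cite{CCV}, and configurations that beat every known lattice have been found in dimension $20$ \cite{CCV} and in dimensions $10$, $11$, and $12$ \cite{Park}. Theorem~\ref{thm:main} proves a strong form of their conclusion in three dimensions.

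Section~\ref{sec:background} collects the facts we need about the lattices and their auxiliary functions. Section~\ref{sec:equality} settles the equality case by an excess decay argument, in the spirit of De Giorgi's regularity theory. Section~\ref{sec:proof} completes the proof by analytic continuation and a Newton iteration, like those used in KAM theory. Section~\ref{sec:consequences} gives consequences for point processes and stability.

\section{Configurations and auxiliary functions}\label{sec:background}

Fix $d\in\{2,8,24\}$, and write $\Lambda=\Lambda_d$ and $R=r_d$. We set $e_k(x)=e^{2\pi i\ip kx}$ and $\widehat\varphi(k)=\int\varphi\,e_{-k}$, and we extend $\ip\cdot\cdot$ bilinearly to $\C^d$. The \emph{spectrum} of a function is the support of its Fourier transform. We write $A\lesssim B$ for $A\le CB$; constants $c,C>0$ may change from line to line.

Suppose $X$ has gap $r>0$. Applying \eqref{eq:gap} to the translates of a nonnegative function bounds the number of particles in a unit ball in terms of $r$ and $d$. It follows that $X$ has density~$1$, and that \eqref{eq:gap} extends to continuous integrable functions with compact spectrum in $B_r$. It also follows that any sequence of configurations with gaps tending to $r$ has a vaguely convergent subsequence, whose limit has gap $r$.

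Let $M$ be the set of minimal vectors of the dual lattice $\Lambda^*$, which have length $R$. We use three standard facts \cite{SPLAG}: the set $M$ generates $\Lambda^*$, the matrix $\sum_{\xi\in M}\xi\xi^{t}$ is scalar, and for each $\xi\in M$ the vectors $\xi'\in M$ with $\xi-\xi'\in M$ span $\R^d$. (There are $2$, $56$, or $4600$ such vectors.) The last fact has two consequences.
\begin{enumerate}
\item[(M1)] The elements of $M$ outside any proper subspace generate $\Lambda^*$.
\item[(M2)] A symmetric matrix $E$ with $\ip\xi{E\xi}=0$ for all $\xi\in M$ is zero.
\end{enumerate}
Because $M$ contains only finitely many bases of $\R^d$, there is also a constant $c_0>0$ with the following property.
\begin{enumerate}
\item[(M3)] For each unit vector $n$, the vectors $\xi\in M$ with $|\ip\xi n|<c_0$ lie in a proper subspace. Hence those with $\ip\xi n\ge c_0$ span $\R^d$.
\end{enumerate}

There is a real radial Schwartz function $f$ such that, with $g=\widehat f$,
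\[
f(0)=g(0)=1,\qquad g\ge0,\qquad f(k)\le0\ \text{ for }|k|\ge R.
\]
Every zero $x$ of $g$ has $|x|^2$ in $R^2\Z_{>0}$, $2\Z_{>0}$, or $2\Z_{>1}$, for $d=2$, $8$, or $24$, respectively. When $d\in\{8,24\}$, every zero $k$ of $f$ with $|k|\ge R$ has $|k|^2\in2\Z$. For $d=8$ and $24$ these results are from \cite{V,CKMRV}; Sections~3 and~4.1 of \cite{CCV} locate the statements about zeros. For $d=2$, see Theorem~1.1 and Sections~4 and~5 of \cite{OAI}.

By Poisson summation, $f$ vanishes on $\Lambda^*\setminus\{0\}$ and $g$ vanishes on $\Lambda\setminus\{0\}$. The sign conditions then force $\nabla g=0$ on $\Lambda$ and $\nabla f=0$ on $\Lambda^*\setminus M$. Poisson summation for $\ip k{\nabla f(k)}$ now shows that the radial derivative satisfies
\begin{equation}\label{eq:slope}
f'(R)=-d/(R|M|)<0.
\end{equation}

\begin{proposition}\label{prop:limit}
Every configuration $X$ satisfies $\stealth(X)\le R$. If equality holds, then some limit of translates of $X$ is contained in an isometric copy of $\Lambda$.
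\end{proposition}

\begin{proof}
We follow the proof of Lemma~3.3 in \cite{CCV}. Suppose $X$ has gap $r>0$. The closure of its translation orbit is compact, so it carries an invariant probability measure. This is a stationary, locally square-integrable process of intensity~$1$ whose structure factor vanishes on $B_r$. Theorem~3.1 of \cite{CCV} says that $r\le R$, and that if $r=R$, then almost surely $g(x-x')=0$ for all pairs of distinct particles.

Take a sample with this property. Its differences generate a lattice $\Gamma$, and $\Gamma$ has rank $d$ and covolume at most $1$ because the sample has density~$1$. If $d=2$, then $\sqrt2R^{-1}\Gamma$ is even with determinant at most $3$, so it is $A_2$. Otherwise $\Gamma$ is even and unimodular. When $d=24$ it has no roots, since a subset of full density would contain two points differing by any given root. In each case $\Gamma$ is isometric to $\Lambda$ \cite{SPLAG}.
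\end{proof}

The next lemma says that the gap leaves no room for small vibrations of the lattice, except at long wavelengths.

\begin{lemma}\label{lem:span}
The Voronoi cell of $\Lambda^*$ lies in $B_R$. There is $c>0$ such that for all $k\ne0$ in this cell and all $(m,b)\in\C\times\C^d$,
\[
|m|+|b|\lesssim\max\big\{|m+\ip{k+\xi}b| : \xi\in\Lambda^*,\ |k+\xi|\le R-c|k|\big\}.
\]
\end{lemma}

\begin{proof}
For small $k$, use $\xi=0$ and the vectors $\xi\in M$ with $\ip\xi k\le-c_0|k|$. By compactness, it remains to show that for $k\notin\Lambda^*$, the set $(k+\Lambda^*)\cap B_R$ lies in no affine hyperplane. This is clear for $d=2$, because every point of an equilateral triangle of side $R$, other than a vertex, is at distance less than $R$ from all three vertices.

Let $d\in\{8,24\}$, and suppose a nonzero real affine function $\ell(y)=a+\ip vy$ vanishes on this set. Poisson summation gives
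\[
\sum_{\xi\in\Lambda^*}\ell(k+\xi)^2f(k+\xi)=a^2+\frac1{4\pi^2}\sum_{\lambda\in\Lambda\setminus\{0\}}\partial_v^2g(\lambda)\big(1-\cos2\pi\ip\lambda k\big),
\]
where we have used the identity $\sum_{\lambda\in\Lambda}\partial_v^2g(\lambda)=0$, obtained from Poisson summation with $k=0$ and $a=0$. The right side is nonnegative and every term on the left is nonpositive, so all those terms vanish. Thus $|k+\xi|^2\in2\Z$ whenever $\ell(k+\xi)\ne0$. Every vector of $\Lambda^*$ is a difference of two such vectors $\xi$, so $k$ has integral inner products with $\Lambda^*$. Hence $k\in\Lambda=\Lambda^*$, a contradiction.
\end{proof}

\section{The equality case}\label{sec:equality}

\begin{theorem}\label{thm:equality}
Every configuration with gap $R$ is isometric to $\Lambda$.
\end{theorem}

Proposition~\ref{prop:limit} provides a large ball on which $X$ nearly agrees with $\Lambda$. We will spread this agreement to all larger balls, and then show that the error decays so fast that it must be zero.

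Throughout this section $X$ has gap $R$, sums over $x$ run over $X$, and $\nu=\mu_X-\mu_\Lambda$. Thus $\nu$ annihilates integrable functions with compact spectrum in $B_R$. Let $\lambda(x)$ be a point of $\Lambda$ nearest to $x$, and set
\[
u(x)=x-\lambda(x),\qquad q(x)=|u(x)|^2,\qquad q_\xi(x)=1-\cos2\pi\ip\xi x.
\]
For $\xi\in M$ and every proper subspace $V$, Taylor expansion and (M1) give
\begin{equation}\label{eq:q}
e_\xi=1+2\pi i\ip\xi u+O(q),\qquad q_\xi\lesssim q\lesssim\sum_{\xi'\in M\setminus V}q_{\xi'}.
\end{equation}
The \emph{excess} of a ball $B$ is $\cE(B)=\sum_{x\in B}q(x)$.

We fix a small $\eps>0$, depending only on $d$, and let $L$ be large. The notation $A\lessapprox B$ means $A\lesssim L^{C\eps}B$, where the exponent $C$ does not depend on $\eps$. An error is \emph{negligible} if it is $O(L^{-N})$ for every $N$. Such errors will always be dominated by other terms, and we often omit them.

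Let $\chi_0\colon\R^d\to[0,1]$ be smooth and radial, equal to $1$ on $B_1$, and supported in $B_2$. Given a center $y$, put
\[
\chi(x)=\chi_0((x-y)/L),\qquad\omega=L^{-1+\eps},\qquad T=\widehat{\chi\nu}.
\]
The functions $\chi$ and $\chi^2$ have spectrum in $B_\omega$, up to errors whose Schwartz seminorms (centered at $y$) are negligible. In particular, $\nu(\chi^2)$ is negligible, and so is $T$ on $B_{R-2\omega}$. The next three lemmas assume that
\begin{equation}\label{eq:hyp}
\cE(B_{3L}(y))\le\delta L^d,\qquad\text{where }\delta\ge L^{-d}.
\end{equation}

\subsection{Three local estimates}

For $\lambda\in\Lambda$, let $1+m_\lambda$ be the number of particles with $\lambda(x)=\lambda$, and let $b_\lambda$ and $q_\lambda$ be the sums of $u$ and $q$ over them. Define the $\Lambda^*$-periodic functions
\[
\mathbf m(k)=\sum_\lambda\chi(\lambda)m_\lambda e_{-k}(\lambda),\qquad
\mathbf b(k)=\sum_\lambda\chi(\lambda)b_\lambda e_{-k}(\lambda).
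\]

\begin{lemma}\label{lem:linear}
We have $\int_{B_{2R}}|T|^2\lesssim\delta L^d$ and
\[
\cE(B_{L/2}(y))\lesssim\sum_\lambda\chi(\lambda)^2q_\lambda^2+\delta L^{d-2}+\int_{|k|\le C\omega}|\mathbf b(k)|^2\,dk.
\]
\end{lemma}

\begin{proof}
In the definition of $T$, expand $e_{-k}(x)=e_{-k}(\lambda(x))e_{-k}(u(x))$ in powers of $u(x)$, and use $\chi(x)=\chi(\lambda(x))+O(|u(x)|/L)$. Applying Parseval's identity to each term yields $T(k)=\mathbf m(k)-2\pi i\ip k{\mathbf b(k)}+Z(k)$, with
\[
\int_{B_{2R}}|Z|^2\lesssim\sum_\lambda\chi(\lambda)^2q_\lambda^2+\delta L^{d-2}.
\]
On the Voronoi cell $T$ is negligible, so $|\mathbf m|\lesssim|\mathbf b|+|Z|$ there. Since $|b_\lambda|^2+q_\lambda^2\lesssim q_\lambda$, the first assertion follows.

For $k$ in the cell with $|k|\ge C\omega$, Lemma~\ref{lem:span} bounds $|\mathbf m(k)|+|\mathbf b(k)|$ by the values of $|Z|$ on $(k+\Lambda^*)\cap B_R$. Therefore
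\[
\sum_\lambda\chi(\lambda)^2\big(m_\lambda^2+|b_\lambda|^2\big)\lesssim\int_{B_{2R}}|Z|^2+\int_{|k|\le C\omega}|\mathbf b|^2.
\]
Finally, $q_\lambda=|b_\lambda|^2$ if $m_\lambda=0$, and $q_\lambda\lesssim m_\lambda^2$ otherwise.
\end{proof}

By \eqref{eq:slope}, $|f(k)|$ is comparable to $\big||k|-R\big|$ on a fixed shell $\Sigma$ around the sphere of radius $R$. Let
\[
\cD=\int_\Sigma\big||k|-R\big|\,|T(k)|^2\,dk.
\]
The following estimate is a localized linear programming bound.

\begin{lemma}\label{lem:LP}
We have $c\,\cD+\sum_x\ip{\nabla(\chi^2)(x)}{u(x)}\le CL^{\eps}\delta L^{d-1}$.
\end{lemma}

\begin{proof}
Let $Q(\sigma)=\iint g(x-x')\,d\sigma(x)\,d\sigma(x')$ and $G=g*(\chi\mu_\Lambda)$. We have $Q(\chi\mu_X)\ge\mu_X(\chi^2)$ because $g\ge0$, while $Q(\chi\mu_\Lambda)=\mu_\Lambda(\chi^2)$. Subtracting, we find that up to a negligible error,
\[
0\le Q(\chi\nu)+2\nu(H),\qquad\text{where }H=\chi\cdot(G-\chi).
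\]
Now $T$ is negligible on $B_{R-2\omega}$, $f=O(\omega)$ on the rest of $B_R$, and $f\le0$ outside $B_R$. Lemma~\ref{lem:linear} therefore gives
\[
Q(\chi\nu)=\int f|T|^2\le-c\,\cD+C\omega\delta L^d.
\]

By Poisson summation, $\sum_\lambda g(x-\lambda)=1$ for all $x$. Thus
\[
G(x)-\chi(x)=\sum_\lambda g(x-\lambda)\big(\chi(\lambda)-\chi(x)\big),
\]
and the second derivatives of $H$ are $O(1/L)$. On $\Lambda$ we have $G=\chi$ and $\nabla G=0$, so $H=0$ and $\nabla H=-\chi\nabla\chi$ there. Hence $2H=-\ip{\nabla(\chi^2)}u+O(q/L)$, and summing over $X$ completes the proof.
\end{proof}

Informally, Lemma~\ref{lem:LP} says that the crystal is not compressed on average. The gap also prevents it from stretching along any minimal vector, and a defect on a line in such a direction would force strict compression. The next lemma, which plays the role of Hopf's lemma, combines these facts.

\begin{lemma}\label{lem:hopf}
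Suppose $\delta\ge L^{-1/3}$, and let $\xi\in M$. Then
\[
\Big|\sum_x\partial_\xi(\chi^2)(x)\ip\xi{u(x)}\Big|\lessapprox\delta L^{d-1}.
\]
For each fixed $K$, the sum of $q_\xi(x)$ over the particles within distance $L/2$ of the segment $\{y+s\xi:|s|\le KL\}$ is $\lessapprox\delta L^d$.
\end{lemma}

\begin{proof}
Choose coordinates with $y=0$ and $\xi=(R,0,\dots,0)$, and put $p=\chi^2$. Let $|D|$ be the Fourier multiplier $2\pi|k_1|$, so that
\[
|D|p(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{p(x)-p(x+s\xi/R)}{s^2}\,ds.
\]
The function $\psi=|D|p+i\partial_1p$ has spectrum in $\{k_1\le0\}$. It is supported within distance $2L$ of the first axis, and $|\psi(x)|\lesssim L/(L^2+x_1^2)$. Let $\widetilde\psi(x)=\psi(x)\exp(-2\pi iL^{-3/2}x_1)$. Up to a negligible error, its spectrum lies in $\{|k|\le2\omega,\ k_1\le-L^{-3/2}\}$. This set and its translate by $\xi$ both lie in $B_R$, because $\omega^2=o(L^{-3/2})$. Since $1-e_\xi$ vanishes on $\Lambda$, we conclude that $\sum_x(1-e_\xi(x))\widetilde\psi(x)$ is negligible.

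Replacing $\widetilde\psi$ with $\psi$ costs $O(L^{d-3/2}\log L)=O(\delta L^{d-1})$. Taking real parts and using \eqref{eq:q} and \eqref{eq:hyp}, we obtain
\[
\frac{2\pi}R\sum_x\partial_\xi p(x)\ip\xi{u(x)}=t_\xi+O(\delta L^{d-1}),\qquad
t_\xi=-\sum_{x\notin B_{3L}}q_\xi(x)\,|D|p(x).
\]
Outside $B_{3L}$ we have $-|D|p\ge0$, and $-|D|p\gtrsim1/L$ near the segment. In particular, $t_\xi\ge0$. On the other hand, the sum of the left side over $\xi\in M$ is a positive multiple of $\sum_x\ip{\nabla p}u$, which Lemma~\ref{lem:LP} bounds from above. Thus every $t_\xi$ is $\lessapprox\delta L^{d-1}$, and both assertions follow.
\end{proof}

\subsection{Decay of the excess}

For a function $\varphi$, write $\varphi_r(x)=r^{-d}\varphi(x/r)$. Fix a real, even Schwartz function $\kappa$ such that $\widehat\kappa=1$ near the origin and $\widehat\kappa$ is supported in a ball on which $\widehat{\chi_0^2}$ has no zeros. The \emph{mean displacement} at scale $r$ is
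\[
U_r=\kappa_r*(u\mu_X).
\]

\begin{proposition}\label{prop:gain}
Let $L^{-d}\le\delta\le1$ and $r=L^{1-2\eps}$. If $\cE(B_{3L})\le\delta L^d$ and $|U_r|\le\delta$ on $B_{2L}$, then
\[
\cE(B_{L/2})\lessapprox\delta^{1+1/(d+1)}L^d.
\]
\end{proposition}

\begin{proof}
Take $y=0$. If $\varphi$ is a component of $\nabla(\chi^2)$, or $\varphi=\chi e_{-k}$ with $|k|\le C\omega$, then $\varphi-\kappa_r*\varphi$ is negligible, and hence so is $\sum_x\varphi u-\int\varphi U_r$. Lemma~\ref{lem:LP} therefore yields
\[
\cD\lessapprox\delta L^{d-1}.
\]
Also $\mathbf b(k)=\sum_x\chi e_{-k}u+O(\delta L^d)=O(\delta L^d)$ for $|k|\le C\omega$, so the integral of $|\mathbf b|^2$ in Lemma~\ref{lem:linear} is $\lessapprox\delta^2L^d$. The term $\delta L^{d-2}$ there is small enough as well. It remains to bound $\sum\chi(\lambda)^2q_\lambda^2$.

Let $P$ be a probability density comparable to $(1+|x|)^{-d-1}$ with spectrum in $B_1$; for example, convolve that function with a nonnegative bandlimited Schwartz function. For $\rho$ at least a large constant $\rho_0$, set
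\[
G^\rho_\xi=P_\rho*(\chi q_\xi\mu_X),\qquad G^\rho=\sum_{\xi\in M}G_\xi^\rho.
\]
Since $q_\xi$ vanishes on $\Lambda$,
\[
\widehat{G^\rho_\xi}(k)=\widehat P(\rho k)\Big(T(k)-\tfrac12T(k+\xi)-\tfrac12T(k-\xi)\Big),
\]
and the term $T(k)$ is negligible.

Let $\rho\le s\le\rho^{3/2}$, $|t|\le s$, and $|k|\le1/\rho$. If $|\ip k\xi|\le|k|^2$, then $|e_k(t\xi)-1|^2\lesssim1/\rho$. Otherwise $|e_k(t\xi)-1|^2\lesssim s|\ip k\xi|\lesssim s\big||k\pm\xi|-R\big|$ for both signs. Let $A_\xi$ denote averaging over translations by $t\xi$ with $|t|\le s$. Plancherel's theorem shows that $E=\sum_\xi|G^\rho_\xi-A_\xi G^\rho_\xi|$ satisfies
\[
\|E\|_2^2\lesssim\rho^{-1}\|G^\rho\|_2^2+s\cD.
\]

By \eqref{eq:q}, for every proper subspace $V$ we have the pointwise bound
\[
G^\rho\lesssim\sum_{\xi\in M\setminus V}A_\xi G^\rho+E.
\]
Apply it $d$ times, each time with $V$ spanned by the directions already used. This bounds $G^\rho$ by a sum of terms $A_{\xi_1}\cdots A_{\xi_d}G^\rho$ with $\xi_1,\dots,\xi_d$ linearly independent, plus an error of $L^2$ norm $O(\|E\|_2)$. Each such term is $O(G^s)$ pointwise, because $A_{\xi_1}\cdots A_{\xi_d}P_\rho\lesssim P_s$. When $\rho_0$ is large we can absorb $\rho^{-1}\|G^\rho\|_2^2$ to get
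\[
\|G^\rho\|_2^2\lesssim\|G^s\|_2^2+s\cD.
\]

It takes $O(\log\log L)$ such steps to go from $\rho_0$ to $\ell=L\delta^{1/(d+1)}$, so the constants multiply to a power of $\log L$. Furthermore, $\|G^\ell\|_2^2\le\|G^\ell\|_1\|G^\ell\|_\infty\lesssim\ell^{-d}\delta^2L^{2d}$. Thus
\[
\|G^{\rho_0}\|_2^2\lessapprox\ell^{-d}\delta^2L^{2d}+\ell\delta L^{d-1}=2\delta^{1+1/(d+1)}L^d.
\]
This completes the proof, since $\sum\chi(\lambda)^2q_\lambda^2\lesssim\|G^{\rho_0}\|_2^2+\delta L^{d-2}$.
\end{proof}

\begin{proposition}\label{prop:double}
Suppose $L$ is sufficiently large and $\cE(B_L)\le L^{d-1/4}$. Then there is an isometry $\phi$, moving each point of $B_L$ by at most $L^{-1/16}$, such that $\phi(X)$ satisfies $\cE(B_{2L})\le(2L)^{d-1/4}$.
\end{proposition}

\begin{proof}
Let $\delta=L^{-1/4}$. We first show that $\cE(B_{50L})\lessapprox\delta L^d$. Choose $c>0$ with $(1+c)(1-c_0^2/R^2)^{1/2}\le1-c$, and suppose this bound holds for $B_{L'}$, where $L\le L'\le50L$. Let $L'/2\le|z|\le(1+c)L'$. If $\xi\in M$ and $|\ip\xi z|\ge c_0|z|$, then the line $z+\R\xi$ contains a point $y$ with $|y|\le(1-c)L'$. Lemma~\ref{lem:hopf}, at center $y$ and scale $cL'/3$, bounds the sum of $q_\xi$ over $B_{cL'/6}(z)$. By (M3) and \eqref{eq:q}, it follows that $\cE(B_{cL'/6}(z))\lessapprox\delta L^d$. A bounded number of these balls cover $B_{(1+c)L'}\setminus B_{L'}$, and a bounded number of repetitions reach radius $50L$.

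Next let $r=(4L)^{1-2\eps}$ and $\widetilde U=(\chi_0^2)_r*(u\mu_X)$. The first assertion of Lemma~\ref{lem:hopf}, at scale $r$, gives $|\partial_\xi\ip\xi{\widetilde U}|\lessapprox\delta/L$ on $B_{45L}$ for all $\xi\in M$. By the choice of $\kappa$, we have $U_r=\kappa'_r*\widetilde U$ for some Schwartz function $\kappa'$. Hence (M2) shows that the symmetric part of $DU_r$ is $\lessapprox\delta/L$ on $B_{40L}$. Korn's inequality in $L^p$ with $p>d$, together with Morrey's inequality, provides a map $a(x)=Wx+b$ with $W$ skew-symmetric and
\[
|U_r-a|\lessapprox\delta\quad\text{on }B_{40L}.
\]
The Cauchy--Schwarz inequality gives $|U_r|\lessapprox\delta^{1/2}$ there, and thus $|a|\lessapprox\delta^{1/2}$.

Let $\phi(x)=e^{-W}x-b$, so that $|\phi(x)-x+a(x)|\lessapprox\delta/L$ on $B_{40L}$. For $|t|\le1$ we have $u(x+t)=u(x)+t+O(q(x)+|t|^2)$. Therefore
\[
q(\phi(x))\lessapprox q(x)+\delta\quad\text{and}\quad|u(\phi(x))-u(x)+a(x)|\lessapprox q(x)+\delta
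\]
on $B_{40L}$. The first inequality shows that $\phi(X)$ has excess $\lessapprox\delta L^d$ in $B_{20L}$. By the second, its mean displacement at $y\in B_{20L}$ is
\[
\sum_x\kappa_r(y-\phi(x))\,u(\phi(x))=\sum_x\kappa_r(y-x)\big(u(x)-a(x)\big)+O(L^{C\eps}\delta).
\]
The last sum equals $U_r(y)-a(y)$ by \eqref{eq:gap}, so it too is $\lessapprox\delta$. Proposition~\ref{prop:gain} at scale $4L$ now bounds the excess of $\phi(X)$ in $B_{2L}$ by $CL^{C\eps}\delta^{1+1/(d+1)}L^d$. This is at most $(2L)^{d-1/4}$ when $\eps$ is small and $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
By Proposition~\ref{prop:limit}, we can move $X$ so that the hypothesis of Proposition~\ref{prop:double} holds for some large $L_0$. Apply that proposition at the scales $2^jL_0$. The displacements are summable, so the compositions of the isometries converge. After moving $X$ by their limit, we have
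\begin{equation}\label{eq:beta}
\cE(B_L)\lesssim L^{d-\beta}\quad\text{for all }L\ge1
\end{equation}
with $\beta=1/8$. We will improve the exponent without moving $X$ again.

Assume \eqref{eq:beta} with $1/8\le\beta\le d$. By the Cauchy--Schwarz inequality, $U_\rho\to0$ pointwise as $\rho\to\infty$. The spectrum of $\kappa-\kappa_2$ lies in an annulus, so we can write this function as a finite sum of Schwartz functions $\psi$, each with spectrum in a narrow sector of that annulus. By (M3), for each $\psi$ there is a basis of $\R^d$ in $M$ whose elements $\xi$ satisfy $\ip k\xi\ge c|k|$ on the sector. For large $\rho$, the function $x\mapsto\psi_\rho(y-x)(1-e_\xi(x))$ then has spectrum in $B_R$ and vanishes on $\Lambda$, so its sum over $X$ is zero. It follows from \eqref{eq:q} that
\[
|\psi_\rho*(u\mu_X)(y)|\lesssim\sum_x|\psi_\rho(y-x)|\,q(x)\lessapprox\max(\rho,L)^{-\beta}
\]
for $y\in B_{2L}$ and $\rho\ge r=L^{1-2\eps}$. Summing $U_\rho-U_{2\rho}$ over $\rho=2^jr$ gives $|U_r|\lessapprox L^{-\beta}$ on $B_{2L}$. If $\eps$ is small enough, Proposition~\ref{prop:gain} now yields \eqref{eq:beta} with $\beta$ replaced by $\beta\big(1+1/(2d+2)\big)$.

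After finitely many steps, \eqref{eq:beta} holds with $\beta>d$, and letting $L\to\infty$ shows that $q=0$ on $X$. Thus $\nu$ is supported on $\Lambda$, and $\widehat\nu$ is $\Lambda^*$-periodic. Since $\widehat\nu$ vanishes on $B_R$, which contains the Voronoi cell, we conclude that $\nu=0$.
\end{proof}

Compactness turns Theorem~\ref{thm:equality} into a statement about every ball.

\begin{corollary}\label{cor:local}
For all $\ell,\sigma>0$ there is $\gamma>0$ with the following property. If $X$ has gap $R-\gamma$, then on each ball of radius $\ell$ it agrees with a set obtained from an isometric copy of $\Lambda$ by moving each point by at most $\sigma$.
\end{corollary}

\section{Proof of the main theorem}\label{sec:proof}

Now let $X$ have gap $R-\gamma$. Corollary~\ref{cor:local} excludes defects when $\gamma$ is small, but it allows the crystal to bend slowly. We will describe the bending by holomorphic charts and show that their domains can be enlarged indefinitely, so that Liouville's theorem applies.

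In this section, $o(\cdot)$ refers to the joint limit $\gamma\to0$, $w\to\infty$, with the other parameters fixed, uniformly in $X$ and in the location. Powers of $w$ are absorbed into $e^{o(w)}$. Let
\[
\cT(x_0;\ell,H)=\{x+iy\in\C^d:|x-x_0|<\ell,\ |y|<H\}.
\]
Inner products in $\Lambda$ take discrete values. We can therefore fix $\eps_0\in(0,1/10)$ such that a linear map within $\eps_0$ of an orthogonal map is itself orthogonal if it takes a rotated copy of $\Lambda$ into $\Lambda$.

\begin{definition}
A \emph{chart} at $x_0$ of \emph{width} $w$, \emph{precision} $a$, and \emph{extent} $K\ge2$ is a holomorphic map $\Psi\colon\cT(x_0;Kw,w)\to\C^d$ that is real at real points, has $D\Psi$ everywhere within $\eps_0$ of a fixed orthogonal matrix, and satisfies
\[
\dist(\Psi(x),\Lambda)\le e^{-a}\quad\text{for all }x\in X\cap B_{Kw}(x_0).
\]
\end{definition}

The precision will always be a fixed multiple of $w$.

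\subsection{Preliminaries}

\begin{lemma}\label{lem:flat}
Let $\Psi$ be a chart, and fix $t<1$. On $\cT(x_0;tKw,tw)$ we have $D\Psi=O+o(1)$ for some constant orthogonal matrix $O$. Each point of $\Lambda\cap\Psi(B_{tKw}(x_0))$ is within $e^{-a}$ of the image of exactly one particle. If two such smaller tubes overlap, their matrices $O$ agree up to $o(1)$ after composing one chart with an automorphism of $\Lambda$.
\end{lemma}

\begin{proof}
Cauchy's estimate gives $D^2\Psi=O(1/w)$ on the smaller tube. Near any real point $x_1$ of it, $X$ is within $o(1)$ of a coset of a lattice $\Lambda'$ isometric to $\Lambda$, by Corollary~\ref{cor:local}. Along any sequence for which $\Lambda'$ and $D\Psi(x_1)$ converge, the limiting matrix maps the limiting lattice into $\Lambda$. It is therefore orthogonal, and it maps that lattice onto $\Lambda$. This proves the second assertion, and it reduces the third to the first. Finally, any limit of the maps $(\Psi(x_0+wz)-\Psi(x_0))/w$ is holomorphic with orthogonal derivative at real points, and hence affine. The first assertion follows from Montel's theorem.
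\end{proof}

To localize with exponential accuracy we use the entire function
\[
E(z)=\prod_{j=1}^d\bigg(\frac{\sin(\beta z_j)}{\beta z_j}\bigg)^{\lceil w\rceil},\qquad\beta=\frac{2\pi\eps}{\sqrt d\,\lceil w\rceil},
\]
where $\eps>0$ is a new parameter. Its Fourier transform is a probability measure on $\overline{B_\eps}$, and
\[
|E(x+iy)|\le e^{2\pi\eps|y|}\min\big(1,Cw/(\eps|x|)\big)^{\lceil w\rceil}.
\]
Thus, for any $N$, the tails of $E$ beyond a large enough multiple of $w$ contribute $O(e^{-Nw})$ to our sums and integrals. We always take the extent of a chart large enough for these tails to be smaller than all other errors. We can then truncate a sum or integral to the domain of the chart, as in the next lemma.

\begin{lemma}\label{lem:quad}
Let $F$ be holomorphic on $\cT(x_0;\ell,H)$, where $\ell$ and $H$ are comparable to $w$. Suppose $|F(x+iy)|\le e^{2\pi b|y|+o(w)}$, and $|F|\le e^{-Nw}$ where $|x-x_0|\ge\ell/4$. Let $F_0(x)=\chi_0(4(x-x_0)/\ell)F(x)$. Then for $|k|\ge b$ and each fixed $j$,
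\[
|\widehat F_0(k)|\le(1+|k|)^{-j}e^{o(w)}\big(e^{-2\pi(|k|-b)(H-1)}+e^{-Nw}\big).
\]
If $Z$ is a configuration with gap $r$, where $b+1/w\le r\le R$ and $r\gtrsim1$, then
\[
\Big|\sum_{x\in Z}F_0(x)-\int F_0\Big|\le e^{o(w)}\big(e^{-2\pi(r-b)H}+e^{-Nw}\big).
\]
\end{lemma}

\begin{proof}
Shift the contour by $-i(H-1)k/|k|$. By Stokes's theorem, the only additional terms involve derivatives of the cutoff, where $|F|\le e^{-Nw}$. The same argument applies to derivatives of $F_0$, which gives the factor $(1+|k|)^{-j}$. For the second estimate, write $F_0=F_1+F_2$ using a smooth frequency cutoff, with $F_1$ having spectrum in $B_r$ and $F_2$ having spectrum outside $B_{r-1/w}$. Then $F_1$ satisfies \eqref{eq:gap}. The first estimate, applied to $F$ times monomials in $z-x_0$, bounds $(1+|x-x_0|)^{d+1}|F_2(x)|$ as required.
\end{proof}

We also use the three lines theorem on long rectangles. Suppose $F$ is holomorphic and bounded by $e^{Cw}$ for $|\re\zeta|\le K'$ and $0\le\operatorname{Im}\zeta\le1$, with bounds $e^{A_0w}$ and $e^{A_1w}$ on the lower and upper edges. If $K'$ is large enough in terms of $C$, $A_0$, $A_1$, and $\eps$, then
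\[
|F(is)|\le e^{((1-s)A_0+sA_1+\eps)w}\quad\text{for }0\le s\le1.
\]

\subsection{Increasing the width}

\begin{proposition}\label{prop:width}
There are $c,\theta_0>0$ with the following property. Given $\theta\in(0,\theta_0]$ and $t\in(0,1)$, there is $K_0$ such that for every $K$, all sufficiently small $\gamma$, and all sufficiently large $w$: if $X$ has charts of width $w$, precision $a=2\pi\theta w$, and extent $K_0$ at every point, then it has charts of width $(1+c)w$, precision $ta$, and extent $K$ at every point.
\end{proposition}

\begin{proof}
We construct the chart at the origin. The proof uses a small constant $\rho$ depending only on $d$. We choose $\rho$, $\theta_0$, $\eps$, and $K_0$ in that order, with $\eps$ much smaller than $\theta^2$ and $(1-t)\theta$. Real parts of points will range over a ball of radius $K'w$. We may take $K'$ as large as we like, and we shrink this ball finitely many times without comment. By Lemma~\ref{lem:flat}, after rotating $X$ and composing the charts with automorphisms of $\Lambda$, we may assume that all charts centered in the ball satisfy $D\Psi=I+o(1)$ on their smaller tubes.

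\medskip\noindent\emph{Step 1: Bragg amplitudes.}
Let $h(z)=E(z)\int_{|k|\le\theta+\eps}e_k(z)\,dk$, so that $\widehat h=1$ on $B_\theta$ and $\widehat h=0$ outside $B_{\theta+2\eps}$. For $\xi\in M$, define the entire function
\[
P_\xi(z)=\sum_{x'\in X}h(z-x')\,e_{-\xi}(x').
\]
Let $z=x+iy$ with $|y|\le(1-2\eps)w$, let $\Psi$ be the chart at $x$, and put $A_\xi(z')=e_\xi(\Psi(z')-z')$ and $J=\det D\Psi$. We claim that
\begin{equation}\label{eq:amp}
|P_\xi(z)-A_\xi(z)|+|J(z)-1|\lesssim e^{-2\pi\theta(w-|y|)+C\eps w}.
\end{equation}

Note that $|A_\xi|=e^{o(w)}$ up to height $(1-\eps)w$, and that $e_{-\xi}=A_\xi+O(e^{-a})$ at the particles. Within the allowed error, $P_\xi(z)$ thus equals $\sum_{x'}h(z-x')A_\xi(x')$. By Lemma~\ref{lem:quad} with $b=\theta+2\eps$, we can replace this sum by the integral, and a contour shift turns the integral into $\int h(x-x')A_\xi(x'+iy)\,dx'$. Let $F(x')=E(x-x')A_\xi(x'+iy)$. The last integral is $\int_{|k|\le\theta+\eps}\widehat F_0(k)e_k(x)\,dk$, while the integral over all $k$ is $A_\xi(z)$. Lemma~\ref{lem:quad} with $b=\eps$ and $H=(1-\eps)w-|y|$ bounds the difference.

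Similarly, $\sum_{x'}h(z-x')=1$ by \eqref{eq:gap}. By Lemma~\ref{lem:flat}, this sum agrees with $\sum_\lambda h(z-\Psi^{-1}(\lambda))$ within the allowed error. Lemma~\ref{lem:quad} for $Z=\Lambda$ replaces the latter by $\int h(z-x')J(x')\,dx'$, which approximates $J(z)$ as before. This proves \eqref{eq:amp}.

The map $v\mapsto(e_\xi(v))_{\xi\in M}$ embeds $\R^d/\Lambda$ in $\C^M$. Projecting $(P_\xi(x))_\xi$ to this torus and lifting, we obtain a continuous map $Y_0$ on the real ball such that
\[
|P_\xi-e_\xi(Y_0)|\lesssim e^{-a+C\eps w},\qquad\dist(x+Y_0(x),\Lambda)\lesssim e^{-a+C\eps w}\ \text{ for }x\in X.
\]
From now on we measure $z=x+iy$ in units of $w$, and we divide $Y_0$ by $w$. By \eqref{eq:amp}, $P_\xi$ has no zeros for $|y|\le1-\rho$. There the function $p_\xi=w^{-1}\log P_\xi$, with the branch that is close to $2\pi i\ip\xi{Y_0}$ at real points, satisfies $\re p_\xi=o(1)$ and $Dp_\xi=o(1)$.

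\medskip\noindent\emph{Step 2: bounds beyond the original width.}
There is $c_1>0$ such that every unit vector $n$ can be written as
\[
n=\sum_{\xi\in S}c_\xi\xi,\qquad c_1\le c_\xi\le1/c_1,\qquad\ip\xi n\ge c_1\ \text{ for }\xi\in S,
\]
where $S\subseteq M$ belongs to a finite family of spanning sets. Indeed, $n$ is a positive multiple of the sum of $\ip\xi n\xi$ over the vectors $\xi\in M$ with $\ip\xi n>0$. These vectors span, so the same set works near $n$, and the sphere is compact. Choose bounded real vectors $m_\xi$ with $\sum_{S}m_\xi\xi^t=I$ and $\ip{m_\xi}n=c_\xi$; to do so, take any solution of the first equation and replace its components along $n$. Define
\[
Y_n=\frac1{2\pi i}\sum_{\xi\in S}p_\xi m_\xi.
\]
At real points, $|Y_n-Y_0|$ and $|\det(I+DY_n)-1|$ are $O(e^{-a+C\eps w})$, by \eqref{eq:amp} and Cauchy's estimate.

In the original units, the gap confines the spectrum of $P_\xi$ to the set where $|k|\le2\theta$ and $|k+\xi|\ge R-\gamma$. On this set $\ip k\xi\ge-C\theta^2$. By the Phragm\'en--Lindel\"of principle, $|P_\xi|\le e^{C\theta^2w}$ when $y=(2/c_1)\xi$. The three lines theorem extends this bound to the convex hull of that point and $B_{1-\rho}$. For $\xi\in S$, the convex hull of $(2/c_1)\xi$ and $B_1$ contains $n$ in its interior, uniformly in $n$. Hence there is $c_2>0$, independent of the small constant $\rho$, such that
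\begin{equation}\label{eq:upper}
|P_\xi|\le e^{C\theta^2w}\quad\text{for $\xi\in S$ and $y$ in the convex hull of }B_{1-\rho}\cup B_{3c_2}(n).
\end{equation}

The function
\[
\Gamma=\Big(\prod_{\xi\in S}P_\xi\Big)^d\big(\det(I+DY_n)-1\big)
\]
is a polynomial in the $P_\xi$ and their first derivatives, so it is entire and obeys a bound like \eqref{eq:upper} on a slightly smaller set. It is at most $e^{-\theta w}$ at real points. Applying the three lines theorem along rays from $y=0$, we find that for small $\theta$,
\begin{equation}\label{eq:jac}
|\Gamma|\le e^{-c_3\theta w}\quad\text{for }y\in B_{2c_2}(n),
\end{equation}
where $c_3>0$ depends only on $d$.

\medskip\noindent\emph{Step 3: there are no zeros.}
We claim that no $P_\xi$ with $\xi\in S$ vanishes for $y\in B_{1/2+\rho}(n/2)$. Suppose one does, at a point with real part $x_0$. Let $\mathcal B\subset\C^d$ be the largest open ball about $z_*=x_0+in/2$ in which none of them vanishes, and let $z_0\in\partial\mathcal B$ be a zero. The radius of $\mathcal B$ is within $\rho$ of $1/2$. Every point of $\overline{\mathcal B}$ with $|y|>1-\rho$, including $z_0$, is therefore within $O(\sqrt\rho)$ of $x_0+in$. For $z\in\mathcal B$, let
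\[
F_\xi(z)=Dp_\xi(z)[z_*-z].
\]

We first show that $\re F_\xi\ge-C\theta^2$ on $\mathcal B$. This is clear if $|y|\le1-\rho$. Otherwise consider $\Pi(\zeta)=P_\xi(z_*+\zeta(z-z_*))$. It is at most $e^{C\theta^2w}$ for $|\zeta-1|\le c_2$ by \eqref{eq:upper}, it is at least $e^{-o(w)}$ in absolute value at $\zeta=1-5\rho$, and it has no zeros in the unit disk. Jensen's formula and Landau's lemma \cite[Section~3.9]{T} give
\[
wF_\xi(z)=-\frac{\Pi'(1)}{\Pi(1)}=\sum_j\frac1{\zeta_j-1}+O(\theta^2w),
\]
where the sum is over $O(\theta^2w)$ zeros of $\Pi$. Each term has real part at least $-1/2$, since $|\zeta_j|\ge1$. The assertion follows.

Now follow the radius $z(s)=z_0+s(z_*-z_0)$ for $0<s\le1/2$. Let $v$ be its unit direction, so that $v=-in+O(\sqrt\rho)$, and let $\tau$ range over unit vectors Hermitian orthogonal to $v$. At $z(s)$, set
\[
\phi=\max_\xi(\re F_\xi+C\theta^2),\qquad N=\max_\xi|F_\xi|,\qquad V=\max_{\xi,\tau}|Dp_\xi[\tau]|.
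\]
The ball $\mathcal B$ contains complex disks about $z(s)$ of radius $cs$ in direction $v$ and radius $c\sqrt s$ in direction $\tau$. Carath\'eodory's inequality for functions with positive real part thus gives
\begin{equation}\label{eq:ode}
\Big|\frac{d}{ds}F_\xi\Big|\lesssim\frac\phi s,\qquad
\Big|\frac d{ds}\big((1-s)Dp_\xi[\tau]\big)\Big|=|DF_\xi[\tau]|\lesssim\frac\phi{\sqrt s}.
\end{equation}
At $s=1/2$, both $N$ and $V$ are $o(1)$.

Consider an interval $[s_1,1/2]$ on which
\begin{equation}\label{eq:boot}
V\le\sqrt\rho\quad\text{and}\quad|P_\xi|\ge e^{-\theta^{3/2}w}\ \text{ for all }\xi\in S.
\end{equation}
On this interval $\det(I+DY_n)=1+o(1)$, by \eqref{eq:jac} where $|y|>1-\rho$ and by Step~1 elsewhere. In a unitary basis beginning with $v$, the first column of $DY_n$ is $O(N)$ and the others are $O(V)$. Hence
\[
\det(I+DY_n)=1+\ip{DY_n[v]}{\overline v}+O(V+VN).
\]
Since $\ip{m_\xi}{\overline v}=ic_\xi+O(\sqrt\rho)$, we conclude that
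\[
\Big|\sum_{\xi\in S}c_\xi F_\xi\Big|\lesssim\theta^2+V+\sqrt\rho\,N.
\]
The coefficients $c_\xi$ are at least $c_1$, and the real parts of the $F_\xi$ are at least $-C\theta^2$. Therefore $\phi\lesssim\theta^2+V+\sqrt\rho\,N$, with a constant independent of $\rho$.

Let $V^*(s)=\theta^2+\max_{[s,1/2]}V$. If $\rho$ is small, the first inequality in \eqref{eq:ode} and Gronwall's lemma give $N(s)\lesssim V^*(s)s^{-1/4}$. The second then gives
\[
V^*(s)\lesssim\theta^2+\int_s^{1/2}V^*(s')\,(s')^{-3/4}\,ds',
\]
and Gronwall's lemma yields $V^*\lesssim\theta^2$. Thus $N\lesssim\theta^2s^{-1/4}$, and integration gives $|\re p_\xi|\lesssim\theta^2$. For small $\theta$ these bounds are strictly stronger than \eqref{eq:boot}, and they do not depend on $s_1$. By continuity \eqref{eq:boot} holds all the way to $s=0$. This contradicts the choice of $z_0$ and proves the claim.

\medskip\noindent\emph{Step 4: gluing.}
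By Step~3, $Y_n$ extends holomorphically to $y\in B_{1/2+\rho}(n/2)$. The Borel--Carath\'eodory inequality and \eqref{eq:upper} give $|DY_n|\lesssim\theta^2$ for $y\in B_{1/2+\rho/2}(n/2)$. Let $W=1+\rho/4$. Then $Y_n$ is defined and satisfies this bound whenever $|y|\le W$ and the direction of $y$ is within $\rho/8$ of $n$, as well as whenever $|y|\le1/2$.

Cover the unit sphere by finitely many of these caps, with centers $n_j$. Two of the maps $Y_{n_j}$ differ by $O(1)$ on a ray in both caps, and by $O(e^{-a+C\eps w})$ at real points. By the three lines theorem, their difference on the ray is at most a constant times
\[
\Delta(y)=\exp\big(-a(1-|y|/W)+C\eps w\big).
\]
By \eqref{eq:amp}, the same bound holds for all pairs when $|y|\le2/w$. Choose a smooth partition of unity $\beta_j(y)$, subordinate to the cones over the caps for $|y|\ge1/w$, with gradients $O(w)$. Then $\widetilde Y=\sum_j\beta_jY_{n_j}$ satisfies $|\bar\partial\widetilde Y|\lesssim w\Delta(y)$.

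We apply H\"ormander's $L^2$ estimate \cite[Theorem~4.4.2]{H} on a bounded convex tube of height $W$, with the plurisubharmonic weight $2a|y|/W$. It provides a holomorphic map $Y$ with $\int|Y-\widetilde Y|^2\Delta^{-2}\lesssim w^2$. Near each point, $Y-Y_{n_j}$ is holomorphic for a suitable $j$. The mean value inequality on balls of radius $c/w$ shows that it and its derivative are $O(w^C\Delta(y))$ for $|y|\le1+\rho/8$. Thus $|DY|\lesssim\theta^2$ in that region, and $|Y-Y_0|\lesssim e^{-a+C\eps w}$ at real points. These bounds persist when we average $Y(z)$ with $\overline{Y(\bar z)}$. In the original units, $z\mapsto z+wY(z/w)$ is the required chart, with $c=\rho/8$.
\end{proof}

\subsection{Increasing the precision}

\begin{proposition}\label{prop:newton}
There are $C_0,\theta_0>0$ with the following property. Given $\theta\in(0,\theta_0]$ and $K$, there is $K_1$ such that for all sufficiently small $\gamma$ and large $w$: if $X$ has a chart at $x_0$ of width $w$, precision $a=2\pi\theta w$, and extent $K_1$, then it has a chart at $x_0$ of width $w/C_0$, precision $3a/2$, and extent $K$.
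\end{proposition}

\begin{proof}
Let $\Psi$ be the chart, let $\sigma=e^{-a}$, and take $\eps=\theta$ in the definition of $E$. By Lemma~\ref{lem:flat}, for $\lambda\in\Lambda\cap\Psi(B_{K_1w/2}(x_0))$ there is a unique particle $x_\lambda$ with $\Psi(x_\lambda)=\lambda+v_\lambda$ and $|v_\lambda|\le\sigma$. Set $v_\lambda=0$ for all other $\lambda$.

Let $\lambda_0\in\Lambda\cap\Psi(B_{K_1w/4}(x_0))$, let $8\theta\le|k|\le R-8\theta$, and put
\[
\varphi(z)=E(z-\lambda_0)\,e_{-k}(z).
\]
Then $\sum_\lambda\varphi(\lambda)=0$ by Poisson summation. Apply Lemma~\ref{lem:quad} to $\varphi\circ\Psi$, with $H=w/2$ and $b=|k|+\theta$. It shows that the sum of $\varphi\circ\Psi$ over $X$ differs from its integral by $O(\sigma^2)$. The integral is $O(\sigma^2)$ as well, by the first estimate of that lemma for $(\varphi\circ\Psi)\,e_{O^tk}$ with $b=\theta$, where $O$ is as in Lemma~\ref{lem:flat}. Taylor expansion now gives
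\[
\sum_\lambda\ip{v_\lambda}{\nabla\varphi(\lambda)}=O(\sigma^2e^{o(w)}).
\]
The left side is $\mathbf m(k)-2\pi i\ip k{\mathbf v(k)}$, where
\[
\mathbf m(k)=\sum_\lambda\ip{v_\lambda}{\nabla E(\lambda-\lambda_0)}e_{-k}(\lambda),\qquad
\mathbf v(k)=\sum_\lambda v_\lambda E(\lambda-\lambda_0)e_{-k}(\lambda)
\]
are $\Lambda^*$-periodic. By Lemma~\ref{lem:span}, there is a constant $C_1$ such that $\mathbf v(k)=O(\sigma^2e^{o(w)})$ for all $k$ in the Voronoi cell with $|k|\ge C_1\theta$. Integrating $\mathbf v(k)e_k(\lambda_0)$ over the cell yields $v_{\lambda_0}=v^\flat(\lambda_0)+O(\sigma^2e^{o(w)})$, where
\[
v^\flat(z)=\sum_\lambda v_\lambda E(z-\lambda)\int_{|k|\le C_1\theta}e_k(z-\lambda)\,dk.
\]
This function is entire, real at real points, and bounded by $\sigma e^{2\pi(C_1+1)\theta|y|+o(w)}$. If $C_0$ is large, it is at most $\sigma^{1/2}$ for $|y|\le2w/C_0$. Therefore $\Psi'=\Psi-v^\flat\circ\Psi$ has derivative $O+o(1)$ up to height $w/C_0$, and
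\[
\Psi'(x_{\lambda_0})=\lambda_0+v_{\lambda_0}-v^\flat(\lambda_0+v_{\lambda_0})=\lambda_0+O(\sigma^2e^{o(w)}).
\]
Thus $\Psi'$ is the required chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:limit} and Theorem~\ref{thm:equality} give the upper bound and the equality case.

Fix $\theta$ small enough for Propositions~\ref{prop:width} and~\ref{prop:newton}. Choose $m$ with $(1+c)^m\ge5C_0/4$, and then $t<1$ with $3t^m/2\ge5/4$. Let $K_0$ be the extent required by Proposition~\ref{prop:width} for $\theta$ and $t$. Let $\mathsf H(w)$ be the statement that $X$ has charts of width $w$, precision $2\pi\theta w$, and extent $K_0$ at every point.

Starting from $\mathsf H(w)$, apply Proposition~\ref{prop:width} $m$ times and then Proposition~\ref{prop:newton} once. The ratio of precision to width decreases during the first $m$ steps, so it stays admissible, and each step can deliver whatever extent the next one needs. The resulting charts have width at least $5w/4$ and precision at least $2\pi\theta\cdot5w/4$. Hence there are $w_0$ and $\gamma_0>0$ such that $\mathsf H(w)$ implies $\mathsf H(5w/4)$ whenever $w\ge w_0$ and $\gamma\le\gamma_0$.

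By Corollary~\ref{cor:local}, there is $\eps_d\in(0,\gamma_0]$ such that $\mathsf H(w_0)$ holds, with isometries as charts, whenever $X$ has gap $R-\eps_d$. For such an $X$, we obtain charts at the origin whose widths and precisions tend to infinity. After we subtract vectors of $\Lambda$, a subsequence converges to an entire map $\Psi$ with bounded derivative, which is affine by Liouville's theorem. It is invertible, and by Lemma~\ref{lem:flat} it maps $X$ bijectively onto $\Lambda$. Thus $X$ is a translate of a lattice.
\end{proof}

\section{Consequences and open problems}\label{sec:consequences}

We first return to the setting of \cite{CCV}, where the stealth radius of a point process is the radius of the largest ball about the origin on which its structure factor vanishes.

\begin{corollary}
Let $d\in\{2,8,24\}$, and let $\eta$ be a stationary, locally square-integrable point process on $\R^d$ with intensity~$1$. If $\stealth(\eta)>r_d-\eps_d$, then $\eta$ is almost surely a translate of a lattice. Moreover, $\stealth(\eta)\le r_d$, with equality if and only if $\eta$ is almost surely isometric to $\Lambda_d$.
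\end{corollary}

\begin{proof}
Let $r=\stealth(\eta)$. Almost every sample is tempered because the intensity is finite. For each test function in \eqref{eq:gap}, the left side has the right mean and variance zero. Using a countable dense set of test functions, we see that almost every sample has gap $r$, and Theorem~\ref{thm:main} applies. Conversely, if almost every sample has gap $r_d$, then these variances vanish for $r=r_d$, and so $\stealth(\eta)\ge r_d$.
\end{proof}

We also obtain a stability estimate that is global and linear in the deficit. Small linear deformations of $\Lambda_d$ show that the linear rate is optimal.

\begin{corollary}
After decreasing $\eps_d$ if necessary, every configuration $X$ with $\stealth(X)>r_d-\eps_d$ is isometric to $A\Lambda_d$ for a positive-definite matrix $A$ with $\det A=1$ and
\[
\|A-I\|\le C_d\big(r_d-\stealth(X)\big).
\]
\end{corollary}

\begin{proof}
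Theorem~\ref{thm:main} and Corollary~\ref{cor:local} give such a representation with $A$ close to $I$. The rest is Voronoi's classical argument. Let $E=A^{-2}-I$ and $\gamma=R-\stealth(X)$. The dual lattice is $A^{-1}\Lambda^*$, so $\ip\xi{E\xi}\ge-2R\gamma$ for all $\xi\in M$. The sum of these quantities is a multiple of $\operatorname{tr}E$, which is $O(\|E\|^2)$ because $\det A=1$. By (M2), $\|E\|\lesssim\gamma+\|E\|^2$, and the result follows.
\end{proof}

Our proof uses compactness and gives no numerical value for $\eps_d$. It would be interesting to find the largest stealth radius of a nonlattice configuration, even in the plane. There, sliding the rows of $\Z^2$ independently shows that it is at least $1$, compared with $r_2=1.0745\ldots$. We also leave open whether the body-centered cubic lattice is stealthiest in $\R^3$, since Section~\ref{sec:equality} depends on a sharp auxiliary function.

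\begin{thebibliography}{99}

\bibitem{BSW} A.~Borichev, M.~Sodin, and B.~Weiss, \emph{Spectra of stationary processes on $\Z$}, in 50 Years with Hardy Spaces, Birkh\"auser, 2018.

\bibitem{BRR} K.~J.~B\"or\"oczky, D.~Radchenko, and J.~P.~G.~Ramos, \emph{A quantitative stability result for the sphere packing problem in dimensions 8 and 24}, arXiv:2303.07908.

\bibitem{CCV} A.~Cohen, H.~Cohn, and M.~Viazovska, \emph{The stealthiest particle configurations in $8$ and $24$ dimensions}, arXiv:2609.03121.

\bibitem{CE} H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem{CKMRV} H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko, and M.~Viazovska, \emph{The sphere packing problem in dimension $24$}, Ann. of Math. \textbf{185} (2017), 1017--1033.

\bibitem{SPLAG} J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere Packings, Lattices and Groups}, third edition, Springer, 1999.

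\bibitem{FPSS} Y.~Fan, J.~K.~Percus, D.~K.~Stillinger, and F.~H.~Stillinger, \emph{Constraints on collective density variables: one dimension}, Phys. Rev. A \textbf{44} (1991), 2394--2402.

\bibitem{FP} M.~Faulhuber and P.~Petersen, \emph{Uniqueness of the hexagonal lattice's universal optimality}, arXiv:2611.06278.

\bibitem{GL} S.~Ghosh and J.~L.~Lebowitz, \emph{Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture}, arXiv:1707.04328.

\bibitem{H} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, third edition, North-Holland, 1990.

\bibitem{LR} R.~Lachi\`eze-Rey, \emph{Maximal rigidity of random measure and uniqueness pairs: stealthy processes, quasicrystals and periodicity}, arXiv:2512.10686.

\bibitem{MST} P.~K.~Morse, P.~J.~Steinhardt, and S.~Torquato, \emph{Ordered and disordered stealthy hyperuniform point patterns across spatial dimensions}, Phys. Rev. Research \textbf{6} (2024), 033260.

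\bibitem{OAI} OpenAI, \emph{A sharp Fourier certificate for planar circle packing}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{Park} J.~Park, \emph{Hadamard configurations and sharp cubic-period bounds for stealth in dimensions 10, 11, and 12}, arXiv:2611.06148.

\bibitem{T} E.~C.~Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, second edition, Oxford University Press, 1986.

\bibitem{TZS} S.~Torquato, G.~Zhang, and F.~H.~Stillinger, \emph{Ensemble theory for stealthy hyperuniform disordered ground states}, Phys. Rev. X \textbf{5} (2015), 021020.

\bibitem{V} M.~Viazovska, \emph{The sphere packing problem in dimension $8$}, Ann. of Math. \textbf{185} (2017), 991--1015.

\bibitem{ZST} G.~Zhang, F.~H.~Stillinger, and S.~Torquato, \emph{Ground states of stealthy hyperuniform potentials. II. Stacked-slider phases}, Phys. Rev. E \textbf{92} (2015), 022120.

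\end{thebibliography}

\end{document}
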